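\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{Dimension conservation for self-similar sets fails for linear maps and holds for curved maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

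\begin{abstract}
We show that Furstenberg's dimension conservation fails for self-similar sets. For every $d\geq2$ there are strongly separated self-similar sets in $\R^d$, of dimension arbitrarily close to $d$, that a linear functional maps injectively onto a set of length zero. In contrast, let $K$ be any self-similar set or graph directed attractor that is not contained in a hyperplane. We show that every smooth map into $\R^k$ which is curved at one point of $K$ is dimension conserving on $K$. If $\dim_HK>k$ then its fibres have dimension exactly $\dim_HK-k$ over a set of positive Lebesgue measure. No separation condition and no condition on the rotations is needed. In the plane this determines which analytic functions conserve dimension on all self-similar sets. We give applications to pinned distance sets and radial projections, and we prove the conjecture of Banaji and Yu on arithmetic products of self-similar sets.
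\end{abstract}

\section{Introduction}

The aim of this paper is to decide when the dimension that a self-similar set loses under a smooth map can be recovered from the fibres. Furstenberg \cite{Fu} called this property dimension conservation. He proved it for linear maps on a class of sets that contains the strongly separated self-similar sets without rotations. Falconer and Jin \cite{FJ} treated planar sets with dense rotations, and Farkas \cite{Fa} used his dimension approximation theorems to pass to graph directed attractors with overlaps. These two extensions lose an $\varepsilon$ in the dimension of the fibres, and for dense rotations they exclude a set of directions. Later Rapaport \cite{Ra2} and Jin and Sahlsten \cite{JS1,JS2} obtained exact conservation in every direction under further assumptions on the similarities. This leaves the question of whether dimension conservation holds for all self-similar sets.

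We show that it does not, and that almost all of the dimension can be lost. We then show that the failure is caused by the linearity of the map. Under a curvature condition at a single point, exact dimension conservation holds whatever the overlaps and rotations are. In particular the image has positive Lebesgue measure as soon as the dimension of the set exceeds that of the target.

Section \ref{s:def} fixes the terminology. The main theorems are stated in Section \ref{s:main}. In Section \ref{s:app} we apply them to distance sets, arithmetic products and radial projections. They are proved in Section \ref{s:proofs}.

\subsection{Definitions and Notations}\label{s:def}

We write a similarity of $\R^d$ as $S(x)=r_ST_Sx+S(0)$, where $r_S>0$ and $T_S$ belongs to the orthogonal group $\mathbb{O}_d$. A nonempty compact set $K$ is \textit{self-similar} if $K=\bigcup_{S\in\Phi}S(K)$ for a finite family $\Phi$ of contracting similarities. The \textit{strong separation condition} (SSC) means that this union is disjoint. The group generated by the $T_S$ is the \textit{transformation group}.

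More generally, take a finite strongly connected directed graph and attach a contracting similarity $S_e$ to each edge $e$. There are unique nonempty compact sets $K_i$, indexed by the vertices, with $K_i=\bigcup_j\bigcup_{e:i\to j}S_e(K_j)$. By a \textit{graph directed set} we mean one of these sets, $K=K_j$, and we always assume that it has more than one point. A graph with one vertex gives a self-similar set. The \textit{cylinders} of $K$ are the sets $S_{e_1}\circ\dots\circ S_{e_n}(K_i)$, where $(e_1,\dots,e_n)$ is a path from $j$ to $i$. Let $\cS$ be the semigroup of the maps $S_{e_1}\circ\dots\circ S_{e_n}$ given by paths from $j$ to $j$. Then $S(K)\subseteq K$ for $S\in\cS$, and every ball centred in $K$ contains such a copy $S(K)$, see \cite[Lemma 2.3]{Fa}. The Hausdorff dimension $\dim_HK$ equals the box dimension of $K$ (see \cite[Chapter 3]{Fal}), so it is additive on Cartesian products of graph directed sets.

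A Lipschitz map $f:K\to\R^k$ is \textit{dimension conserving} if there is $\delta\geq0$ with
\[
\delta+\dim_H\{y\in f(K):\dim_H(K\cap f^{-1}(y))\geq\delta\}\geq\dim_HK,
\]
where the empty set has dimension $-\infty$.

Let $1\leq k\leq d$, let $U\subseteq\R^d$ be open and let $f:U\to\R^k$ be of class $C^3$. We say that $f$ is \textit{curved at} $x$ if
\[
D^2(\xi\cdot f)(x)v\neq0\quad\text{for all }\xi\in\R^k\setminus\{0\}\text{ and }v\in\ker Df(x)\setminus\{0\},
\]
where $D^2$ denotes the Hessian matrix. This is an open condition, and it is preserved by invertible affine changes of the variable $x$. A real valued function is curved wherever its Hessian is invertible. If $d=2$, $k=1$ and $\nabla f(x)\neq0$, the condition only says that the direction of $\nabla f$ has nonzero derivative at $x$.

We write $\cL^k$ for Lebesgue measure, $B(x,r)$ for an open ball, $f\mu$ for the image of a measure $\mu$ under $f$, and $\widehat\mu(z)=\int e^{-2\pi iz\cdot x}\,d\mu(x)$. The positive constants $C$ and $c$ may change from line to line.

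\subsection{The main theorems}\label{s:main}

The first result gives the counterexample.

\begin{thm}\label{t:linear}
Let $d\geq2$ and $\varepsilon>0$. There exist a self-similar set $K\subseteq\R^d$ that satisfies the SSC with $\dim_HK>d-\varepsilon$, and a linear map $L:\R^d\to\R$, such that $L$ is injective on $K$ and $\cL^1(L(K))=0$. In particular, for $\varepsilon\leq1$ the map $L|_K$ is not dimension conserving.

If $d=2$ then the transformation group is a dense group of rotations, and the conclusion holds for the orthogonal projections in a dense $G_\delta$ set of directions.
\end{thm}

An explicit example is the attractor of the nine maps
\begin{equation}\label{e:nine}
z\mapsto\frac{z+p+iq}{7+i},\qquad p,q\in\{0,1,2\},
\end{equation}
of the complex plane. It has dimension $\log81/\log50>1.12$, and its generic projection is injective with image of length zero.

The closest earlier result is due to Rapaport \cite{Ra1}. He constructed a planar self-similar \emph{measure} with dense rotations whose generic projection is singular and has discrete conditional measures. A statement about a measure does not control the projection or the fibres of its support, because it ignores a null set of points. Theorem \ref{t:linear} shows that the zero-dimensional exceptional sets of directions in \cite[Theorem 4.8]{FJ}, \cite[Theorem 1.16]{Fa} and \cite[Theorem C]{SS} cannot be removed. It also shows that the theorem of \cite{JS1}, for rotations dense in $\mathbb{SO}_d$ with $d\geq3$, is false in the plane, and that the arithmetic hypotheses of \cite{Ra2,JS2} cannot be dropped even for sets.

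The next theorem is the main result of the paper. For curved maps there are no exceptions and there is no loss in dimension.

\begin{thm}\label{t:curved}
Let $K\subseteq\R^d$ be either
\begin{enumerate}
\item[(a)] a graph directed set that is not contained in an affine hyperplane, or
\item[(b)] a Cartesian product of $d$ graph directed subsets of $\R$.
\end{enumerate}
Let $s=\dim_HK$, and let $f$ be a $C^3$ map from a neighbourhood of $K$ into $\R^k$ that is curved at some point of $K$. Then $f|_K$ is dimension conserving. More precisely, if $s\leq k$ then $\dim_Hf(K)=s$, and if $s>k$ then
\[
\cL^k\{y\in\R^k:\dim_H(K\cap f^{-1}(y))=s-k\}>0.
\]
\end{thm}

The dimension of $f(K)$ was found by Hochman and Shmerkin \cite[Corollary 1.7]{HS} and Farkas \cite[Theorem 1.6]{Fa} when the transformation group has a dense orbit on the Grassmannian, and by B\'ar\'any \cite[Theorem 2.7]{Ba} for curved functions on planar self-similar sets. Banaji and Yu \cite{BY} and Yu \cite{Yu} proved positive measure for certain nonlinear images when the sets are sufficiently large. The main content of Theorem \ref{t:curved} is the statement on measure and fibres in the whole range $s>k$.

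In the plane the two theorems give a complete answer for analytic functions. The only ones that fail are locally functions of a linear projection.

\begin{thm}\label{t:plane}
Let $U\subseteq\R^2$ be open and connected and let $f:U\to\R$ be real analytic and not constant. The following are equivalent.
\begin{enumerate}
\item[(i)] $f|_K$ is dimension conserving for every self-similar set $K\subseteq U$.
\item[(ii)] $\cL^1(f(K))>0$ for every self-similar set $K\subseteq U$ with $\dim_HK>1$.
\item[(iii)] There is no vector $v\neq0$ such that $v\cdot\nabla f$ vanishes identically.
\end{enumerate}
\end{thm}

\begin{rem}
The examples in Theorem \ref{t:linear} have infinite transformation group. We do not decide whether the $\varepsilon$ can be removed from \cite[Theorem 1.14]{Fa}, which concerns linear maps and finite groups.
\end{rem}

\subsection{Application of the main theorems}\label{s:app}

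We begin with the pinned distance set $D_p(K)=\{|x-p|:x\in K\}$. The dimension of distance sets of self-similar sets was studied by Orponen \cite{Or} and B\'ar\'any \cite{Ba}. Farkas \cite[Theorems 1.9--1.11]{Fa} extended their results to graph directed sets in the plane, and in higher dimensions under conditions on the transformation group. Falconer's conjecture, which has the threshold $d/2$ and concerns the unpinned distance set of a general compact set, is proved in the preprint \cite{OA}. For graph directed sets the threshold is $1$ in every dimension, every pin works, and the size of the spherical sections is determined.

\begin{thm}
Let $K\subseteq\R^d$ be a graph directed set and let $p\in\R^d$. Then $\dim_HD_p(K)=\min\{\dim_HK,1\}$. If $\dim_HK>1$ then
\[
\cL^1\bigl\{r>0:\dim_H\{x\in K:|x-p|=r\}=\dim_HK-1\bigr\}>0.
\]
\end{thm}

\begin{proof}
By strong connectivity the affine hulls of the sets $K_i$ have a common dimension $d'$, and the $S_e$ map them onto one another. Identifying each of them isometrically with $\R^{d'}$ puts us in case (a) of Theorem \ref{t:curved}. On the affine hull of $K$ the Hessian of $|x-p|^2$ is twice the identity, so this function is curved.
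\end{proof}

Next we consider arithmetic products. The dimensions of $K\cdot K$ and $K\cdot K\cdot K$ were studied in \cite{Ba} and \cite[Theorem 1.12]{Fa}. Banaji and Yu \cite[Conjecture 4.5]{BY} conjectured that an arithmetic product of self-similar sets has positive Lebesgue measure whenever the dimensions add up to more than $1$. They proved this under stronger assumptions on the dimensions. We obtain the conjecture in full.

\begin{thm}
Let $d\geq2$, let $E_1,\dots,E_d\subseteq\R$ be graph directed sets and let $s=\sum_i\dim_HE_i$. Then $\dim_H(E_1\cdot\ldots\cdot E_d)=\min\{s,1\}$. If $s>1$ then $\cL^1(E_1\cdot\ldots\cdot E_d)>0$. Moreover, in that case the solutions of $x_1\cdots x_d=y$ with $x_i\in E_i$ form a set of dimension $s-1$ for a set of $y$ of positive measure.
\end{thm}

\begin{proof}
Choose a point of $E_1\times\dots\times E_d$ with nonzero coordinates. After scaling the axes it is $(1,\dots,1)$. There the Hessian of $x_1\cdots x_d$ has eigenvalues $d-1$ and $-1$, so case (b) of Theorem \ref{t:curved} applies.
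\end{proof}

A curved map can have straight fibres. An example is the radial projection $\Pi_p(x)=(x-p)/|x-p|$, studied for large self-similar sets in \cite{Yu,BY}. We find that a graph directed set of dimension greater than $d-1$ is visible from every point.

\begin{thm}\label{t:radial}
Let $d\geq2$ and let $K\subseteq\R^d$ be a graph directed set, or a product of graph directed subsets of $\R$, with $\dim_HK>d-1$. Then $\Pi_p(K\setminus\{p\})$ has positive surface measure for every $p\in\R^d$.
\end{thm}

\begin{proof}
We may take $p=0$. The set $K$ is not contained in a hyperplane, so it has a point $x$ with $x_d\neq0$. Near $x$ the radial projection is given in a chart by $f(x)=(x_1/x_d,\dots,x_{d-1}/x_d)$, and $\ker Df(x)=\R x$. For $\xi\neq0$ the function $g=\xi\cdot f$ is homogeneous of degree zero. Hence $D^2g(x)x=-\nabla g(x)\neq0$, and Theorem \ref{t:curved} applies with $k=d-1$.
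\end{proof}

Positive measure cannot be replaced by nonempty interior in Theorem \ref{t:radial}, and hence not in Theorem \ref{t:curved}. See Remark \ref{r:interior}.

\section{Proof of the main theorems}\label{s:proofs}

We begin with the counterexample. Combining an integer structure with a Baire category argument is an idea of Nazarov, Peres and Shmerkin \cite{NPS} and Rapaport \cite{Ra1}, who applied it to measures. Periodic gaps like those at the end of the proof were used for sets of integers in connection with Erd\H{o}s Problem 125 \cite{Bl}. Injectivity comes from tilting the resonant directions by an amount comparable to the scale.\medskip

\noindent\textit{Proof of Theorem \ref{t:linear}.} Let $m=\lfloor d/2\rfloor$. We identify $\R^d$ with $\mathbb{C}^m$ if $d$ is even and with $\mathbb{C}^m\times\R$ if $d$ is odd. Take distinct primes $p_1,\dots,p_m\equiv1\pmod4$, write $p_j=\pi_j\overline{\pi_j}$ in $\Z[i]$, and put $u_j=\pi_j/\overline{\pi_j}$. By unique factorisation the $u_j$ are multiplicatively independent. Hence the points $(u_1^n,\dots,u_m^n)$, $n\geq1$, are dense in the torus $\mathbb{T}^m=\{v\in\mathbb{C}^m:|v_j|=1\}$.

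Let $b$ be a large multiple of $p_1\cdots p_m$. Let $P$ multiply the $j$-th complex coordinate by $bu_j$, and the real coordinate, if there is one, by $b$. Then $P$ is a similarity of ratio $b$ and $P\Z^d\subseteq\Z^d$. Put $q=\lfloor b/(4d)\rfloor$ and let $K$ be the attractor of the maps $x\mapsto P^{-1}(x+e)$ with $e\in\{0,\dots,q-1\}^d$. Then
\[
\diam K\leq\sqrt d\,\frac{q-1}{b-1}\leq\frac1{4\sqrt d}.
\]
So the SSC holds, and $\dim_HK=d\log q/\log b>d-\varepsilon$ for large $b$. By induction $P^nK\subseteq\Z^d+K$ for all $n$.

Let $\ell_0(x)$ be the sum of the real parts of all the coordinates of $x$, and let $\ell_j(x)=\im x_j$ for $1\leq j\leq m$. These functionals take integer values on $\Z^d$ and have norm at most $\sqrt d$. Therefore
\begin{equation}\label{e:gaps}
\ell_j(P^nz)\in\Z+[-\tfrac14,\tfrac14]\qquad(z\in K-K,\ n\geq0,\ 0\leq j\leq m).
\end{equation}

For $a\in\mathbb{Q}^m$ and $N\geq1$ consider the set of $v\in\mathbb{T}^m$ such that
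\[
\max_j|b^n(u_j^n/v_j-1)-ia_j|<1/N\quad\text{for some }n\geq N.
\]
It is open. It is dense because it contains $(u_j^n\exp(-ia_jb^{-n}))_j$ for all large $n$. Take $v$ in the intersection of these sets, which is a dense $G_\delta$ set. Let $O$ multiply the $j$-th complex coordinate by $v_j$ and fix the real coordinate, and put $L=\ell_0\circ O$.

Suppose that $z\in K-K$ and $L(z)=0$, and let $w=Oz$. For every $a\in\mathbb{Q}^m$ there is a sequence of $n$ along which
\begin{equation}\label{e:tilt}
P^nz-b^nw\longrightarrow(ia_1w_1,\dots,ia_mw_m),
\end{equation}
with an extra coordinate $0$ if $d$ is odd. We apply $\ell_0$ and use $\ell_0(w)=0$ and (\ref{e:gaps}). This gives $\sum_ja_j\im w_j\in\Z+[-\frac14,\frac14]$ for all $a\in\mathbb{Q}^m$, which forces $\im w_j=0$ for every $j$. Now $\ell_j(w)=0$, so applying $\ell_j$ to (\ref{e:tilt}) gives $a_j\re w_j\in\Z+[-\frac14,\frac14]$ for all $a_j\in\mathbb{Q}$. Thus $w_1=\dots=w_m=0$. Since $\ell_0(w)=0$, also $w=0$. Hence $L$ is injective on $K$.

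Taking $a=0$ we see that $\|P^n-b^nO\|\to0$ along a sequence of $n$. So there is an interval $J$ of length $\frac12$ such that $L(K)\subseteq b^{-n}(\Z+J)$ for infinitely many $n$. Then $L(K)$ has no Lebesgue density point, and it has measure zero. For $d=2$ the map $L(x)=\re(vx)$ is an orthogonal projection and $u_1$ is an irrational rotation.\hfill$\square$\medskip

\begin{rem}\label{r:interior}
For $d=2$ the number $b$ need not be an integer, and $\frac14$ can be replaced by any number less than $\frac12$. So the proof applies to (\ref{e:nine}), where $P$ is multiplication by $7+i$ and $\diam K\leq2\sqrt2/(\sqrt{50}-1)<0.47$.

For this $K$, the line $\{x:\re P^n(x-p)=0\}$ misses $K$ whenever $\re P^np\notin\Z+\re K$. Given an open arc of directions, the set of $p$ for which this happens for some line with direction in the arc is open and dense. Hence $\Pi_p(K\setminus\{p\})$ has empty interior for a residual set of $p$, although it has positive length by Theorem \ref{t:radial}.
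\end{rem}

The proof of Theorem \ref{t:curved} has two parts. First we prove a projection theorem for the linear maps $Df(x)$, where $x$ is chosen independently of the measure that is projected. Then we construct measures on $K$ whose small pieces are almost independent of their position, and apply the projection theorem to these pieces.

Let $t>0$. We call a family $\cM$ of probability measures on $\R^d$ \textit{admissible with exponent $t$} if it is invariant under $\mathbb{O}_d$ and there is $A\geq1$ such that every $\mu\in\cM$ has the following properties.
\begin{enumerate}
\item[(M1)] $\spt\mu\subseteq B(0,A)$, and $\mu(B(x,r))\leq Ar^t$ for all $x$ and $r$.
\item[(M2)] For every unit vector $v$ the variance of $v\cdot x$ under $\mu$ is at least $1/A$.
\item[(M3)] For every $\rho\in(0,1]$ we can write $\mu$ as a finite convex combination $\sum_ip_i\,(x_i+\rho\mu_i)$ with $\mu_i\in\cM$.
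\end{enumerate}
Here $x_i+\rho\mu_i$ is the image of $\mu_i$ under $y\mapsto x_i+\rho y$.

The first lemma is a form of the flattening theorem of Khalil \cite{Kh}. We need it uniformly over $\cM$, and we give a direct proof.

\begin{lem}\label{l:flat}
Let $\cM$ be admissible and let $\eta>0$. There are $\kappa,C>0$ such that for all $\mu\in\cM$ and $R\geq1$ the set $\{z\in B(0,R):|\widehat\mu(z)|>R^{-\kappa}\}$ can be covered by $CR^\eta$ balls of radius $1$.
\end{lem}

\begin{proof}
We shall choose a large number $Q$ and then a large even integer $N$. Let $X$ be a sum of $N$ independent random vectors, half with law $\mu$ and half with the law reflected in the origin. The Fourier transform of the law of $X$ is $|\widehat\mu|^N$. We generate the summands step by step, using (M3) repeatedly with $\rho=1/Q$. Given the first $j$ steps the summands are independent, and each has a law $x+Q^{-j}\mu'$ with $\mu'\in\cM$.

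Let $Z_j$ be $Q^jN^{-1/2}$ times the conditional expectation of $X$ given the first $j$ steps. Then $Z_{j+1}=Q(Z_j+Y_j)$. Conditionally on these steps, $N^{1/2}Y_j$ is a sum of $N$ independent centred vectors of norm at most $2A$. By (M2) and the law of total variance, each has variance at least $1/A-A^2/Q^2\geq1/(2A)$ in every direction. We have
\[
e^{-|Z_{j+1}|}\leq e^{-|Z_j|}\,e^{|Y_j|-(Q-1)|Z_j+Y_j|}.
\]
Let $Y$ be a centred Gaussian vector whose variance in every direction is between $1/(2A)$ and $4A^2$. Its density multiplied by $e^{|y|}$ is bounded, so
\[
\E\,e^{|Y|-(Q-1)|z+Y|}\leq C_0Q^{-d}\quad\text{for all }z\in\R^d,
\]
where $C_0$ depends only on $A$ and $d$. As $z$ varies, the integrands are locally equicontinuous and bounded by $e^{|Y|}$. By Hoeffding's inequality the conditional expectation of $e^{2|Y_j|}$ is bounded independently of $N$. The central limit theorem holds uniformly for uniformly bounded summands. Hence, if $N$ is large in terms of $Q$, the same estimate holds conditionally for $Y_j$ with $2C_0$ in place of $C_0$. It follows that $\E e^{-|Z_n|}\leq(2C_0Q^{-d})^n$.

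Choose $Q$ with $2C_0\leq Q^{\eta/2}$. If $|X|\leq Q^{-n}$ then $|Z_n|\leq1+2AN$. Thus $\mathbb{P}(|X|\leq1/R)\leq CR^{\eta/2-d}$ for all $R\geq1$. Take a Schwartz function $\chi\geq0$ with $\chi\geq1$ on $B(0,2)$ and with Fourier transform supported in $B(0,\frac12)$. Then
\[
\int_{B(0,2R)}|\widehat\mu|^N\leq\int|\widehat\mu(z)|^N\chi(z/R)\,dz\leq CR^d\,\mathbb{P}(|X|\leq1/R)\leq CR^{\eta/2}.
\]
The function $\widehat\mu$ is $2\pi A$-Lipschitz. So if $|\widehat\mu(z)|>R^{-\kappa}$, the integral of $|\widehat\mu|^N$ over $B(z,\frac12)$ is at least $cR^{-\kappa(N+d)}$. A maximal $1$-separated set of such points in $B(0,R)$ therefore has at most $CR^\eta$ elements when $\kappa=\eta/(2N+2d)$.
\end{proof}

Fix a smooth probability density $\varphi$ on $\R^k$ that is supported in $B(0,3)$ and bounded below on $B(0,2)$. Put $\varphi_\delta(u)=\delta^{-k}\varphi(u/\delta)$ and $\psi_\delta=\varphi_\delta-\varphi_{2\delta}$. If random vectors $X,X'$ have laws $\lambda,\lambda'$ then
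\begin{equation}\label{e:move}
\|\psi_\delta*\lambda-\psi_\delta*\lambda'\|_1\leq C\delta^{-1}\E|X-X'|.
\end{equation}
For a probability measure $\lambda$ on $\R^k$ we put
\[
h_\alpha(\lambda,\delta)=\lambda\{u:\lambda(B(u,\delta))>\delta^\alpha\}.
\]
After the set in braces is removed, what remains of $\lambda$ gives mass at most $\delta^\alpha$ to every ball of radius $\delta/2$.

Until the end of the proof of Theorem \ref{t:curved} we consider a $C^3$ map $f:\R^d\to\R^k$ whose derivatives of orders $1$, $2$ and $3$ are bounded by a constant $\Gamma$. Let $\Omega$ be the set of $x$ such that
\begin{equation}\label{e:curved}
|Df(x)v|+|D^2(\xi\cdot f)(x)v|\geq|v|/\Gamma\quad\text{for all }v\in\R^d\text{ and }|\xi|=1.
\end{equation}
We write $\mu^x$ for the image of $\mu$ under the linear map $Df(x)$.

Part (i) of the next proposition is of the same nature as the theorems of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, which give the dimension of projections of general sets in a fractal family of directions. Part (ii) is what is needed for positive measure. One induction proves both. The cancellation comes from small changes of the direction, in the spirit of Dolgopyat's method and the fractal uncertainty principle \cite{DJ}.

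\begin{prop}\label{p:proj}
Let $\cM$ be admissible with exponent $t$. The following estimates hold for all $\mu,\nu\in\cM$ with $\spt\nu\subseteq\Omega$ and all $\delta>0$, with constants independent of $\mu$, $\nu$ and $\delta$.
\begin{enumerate}
\item[(i)] If $0\leq\alpha<\min\{t,k\}$ then $\int h_\alpha(\mu^x,\delta)\,d\nu(x)\leq C\delta^c$.
\item[(ii)] If $t>k$ then $\int\|\psi_\delta*\mu^x\|_1\,d\nu(x)\leq C\delta^c$.
\end{enumerate}
\end{prop}

\begin{proof}
Only small $\delta$ need to be considered. Let $\mathbf{P}(\alpha)$ be the statement that the estimate in (i) holds for the exponent $\alpha$, with some $C,c>0$, for all $\mu$, $\nu$ and $\delta$. Clearly $\mathbf{P}(0)$ is true. Fix $\tau\in(0,t)$ and choose $\eta\in(0,\frac13)$ with
\begin{equation}\label{e:eta}
(1-3\eta)t\geq\tau+2\eta.
\end{equation}
Let $\kappa$ be given by Lemma \ref{l:flat}. We may assume that $\kappa\leq\eta$. Put $\gamma=\kappa/2$. This number does not depend on $\alpha$.\medskip

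\textit{Step 1. If $\alpha\leq\tau$ and $\mathbf{P}(\alpha)$ holds, then $\psi_\delta*\mu^x=F_x+E_x$ with}
\begin{equation}\label{e:split}
\int\|F_x\|_2^2\,d\nu(x)\leq C\delta^{\alpha+\gamma-k},\qquad\int\|E_x\|_1\,d\nu(x)\leq C\delta^c.
\end{equation}

Define $\rho$ by $\delta=\rho^{2-2\eta}$, and decompose both $\mu$ and $\nu$ at scale $\rho$ by (M3). Write $\mu=\sum_ip_i(x_i+\rho\mu_i)$, so that $|x_i|\leq2A$. Let $C_1$ be a large constant depending on $A$ and $\Gamma$, let $C_2=C_1+2A\Gamma+1$, and put
\[
e(x)=h_\alpha(\mu^x,C_2\rho)+\sum_ip_i\,h_\alpha(\mu_i^x,\delta/\rho).
\]
By $\mathbf{P}(\alpha)$ we have $\int e\,d\nu\leq C\delta^c$.

Fix one piece $\nu'=x'+\rho\nu''$ of $\nu$. Choose $a\in\spt\nu'$ with $e(a)\leq\int e\,d\nu'$, and put $L=Df(a)$. Write $i\sim l$ if $|L(x_i-x_l)|\leq C_1\rho$. Call the index $i$ \textit{light} if
\begin{equation}\label{e:light}
\sum_{l\sim i}p_l\leq(C_2\rho)^\alpha.
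\end{equation}
If $i$ is not light then $\mu^a(B(Ly,C_2\rho))>(C_2\rho)^\alpha$ for every $y$ in the $i$-th piece of $\mu$. So these indices have total weight at most $h_\alpha(\mu^a,C_2\rho)$.

We remove mass $h_\alpha(\mu_i^a,\delta/\rho)$ from $\mu_i^a$ and scale the rest by $\rho$. This gives a measure $\lambda_i$ with
\begin{equation}\label{e:fine}
\lambda_i(B(u,\delta/2))\leq(\delta/\rho)^\alpha\quad\text{for all }u.
\end{equation}
Let $g_i=\psi_\delta*\lambda_i$, and for $x\in\spt\nu'$ define
\[
F_x(u)=\sum_{i\text{ light}}p_i\,g_i(u-Df(x)x_i).
\]
For such $x$ we have $Df(x)=L+O(\rho)$, and hence $Df(x)(x_i+\rho y)=Df(x)x_i+\rho Ly+O(\rho^2)$ for $|y|\leq A$. By (\ref{e:move}),
\begin{equation}\label{e:error}
\|\psi_\delta*\mu^x-F_x\|_1\leq C(e(a)+\rho^2/\delta)=C(e(a)+\rho^{2\eta}).
\end{equation}

Each $g_i$ is supported in $B(0,C\rho)$. If $C_1$ is large enough, the terms of $F_x$ with indices $i$ and $l$ therefore have disjoint supports unless $i\sim l$. Put
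\[
W(\xi,v)=\Bigl|\int e^{-2\pi i\,\xi\cdot Df(x)v}\,d\nu'(x)\Bigr|,\qquad\Sigma_i(\xi)=\sum_{l\sim i}p_lW(\xi,x_i-x_l).
\]
We expand $\|F_x\|_2^2$, apply Plancherel's formula to each pair $i\sim l$, and integrate in $x$. Using $2|\widehat{g_i}\widehat{g_l}|\leq|\widehat{g_i}|^2+|\widehat{g_l}|^2$ and the symmetry in $i$ and $l$, we get
\begin{equation}\label{e:square}
\int\|F_x\|_2^2\,d\nu'(x)\leq\sum_{i\text{ light}}p_i\int_{\R^k}|\widehat{\lambda_i}(\xi)|^2\,|\widehat{\psi_1}(\delta\xi)|^2\,\Sigma_i(\xi)\,d\xi.
\end{equation}

Let $i$ be light. By (\ref{e:light}) we always have $\Sigma_i(\xi)\leq C\rho^\alpha$. We improve this in the range $\rho^\eta\leq\delta|\xi|\leq\rho^{-\eta}$, that is, when $\rho^{3\eta-1}\leq\rho|\xi|\leq\rho^{\eta-1}$. Taylor's formula for $Df$ at $a$ has an error $O(\rho^2)$ on $\spt\nu'$, and $|\xi|\rho^2\leq\rho^\eta$. Thus
\[
W(\xi,x_i-x_l)\leq|\widehat{\nu''}(z_l)|+C\rho^\eta,\qquad z_l=\rho\,D^2(\xi\cdot f)(a)(x_i-x_l).
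\]
Here $|z_l|\leq C\rho^{\eta-1}<1/\rho$. By Lemma \ref{l:flat}, $|\widehat{\nu''}(z_l)|\leq\rho^\kappa$ unless $z_l$ lies in one of $C\rho^{-\eta}$ unit balls. Suppose that $l\sim i$, $l'\sim i$, and that $z_l$ and $z_{l'}$ lie in the same unit ball. Then (\ref{e:curved}) at the point $a$ gives
\[
|x_l-x_{l'}|\leq\Gamma\Bigl(2C_1\rho+\frac2{\rho|\xi|}\Bigr)\leq C\rho^{1-3\eta}.
\]
By (M1) the indices $l\sim i$ that belong to one ball have total weight at most $C\rho^{(1-3\eta)t}$. With (\ref{e:eta}) and (\ref{e:light}) this yields
\[
\Sigma_i(\xi)\leq C\rho^{(1-3\eta)t-\eta}+C\rho^\alpha(\rho^\kappa+\rho^\eta)\leq C\rho^{\alpha+\kappa}.
\]

The function $\psi_1$ is smooth, compactly supported and of integral zero. Hence $|\widehat{\psi_1}(\zeta)|^2\leq C\min\{|\zeta|,|\zeta|^{-1}\}(1+|\zeta|)^{-k-1}$, which gains a factor $\rho^\eta$ outside the range just considered. So for all $\xi$,
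\[
|\widehat{\psi_1}(\delta\xi)|^2\,\Sigma_i(\xi)\leq C\rho^{\alpha+\kappa}(1+\delta|\xi|)^{-k-1}.
\]
Let $\chi$ be as in the proof of Lemma \ref{l:flat}, now on $\R^k$. By (\ref{e:fine}), for every $\xi_0$ we have
\[
\int|\widehat{\lambda_i}(\xi)|^2\chi(\delta(\xi-\xi_0))\,d\xi\leq C\delta^{-k}\int\lambda_i(B(u,\delta/2))\,d\lambda_i(u)\leq C\delta^{-k}(\delta/\rho)^\alpha.
\]
We sum this over a boundedly overlapping cover of $\R^k$ by balls of radius $1/\delta$. It follows that (\ref{e:square}) is at most $C\delta^{\alpha-k}\rho^\kappa$, and $\rho^\kappa\leq\delta^\gamma$.

Finally we average this bound and (\ref{e:error}) over the pieces $\nu'$. If the pieces overlap, we define $F_x$ as the conditional average given $x$ of the functions constructed for them. By convexity this does not increase either integral. This proves (\ref{e:split}).\medskip

\textit{Step 2. If (\ref{e:split}) holds at all scales, then $\mathbf{P}(\alpha')$ holds for $0\leq\alpha'<\beta$, where $\beta=\min\{\alpha+\gamma,k\}$.}

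Put $\varepsilon=(\beta-\alpha')/2$ and let $n$ be the largest integer with $2^n\delta\leq\delta^{\varepsilon/k}$. We have $\varphi_\delta=\varphi_{2^n\delta}+\sum_{j=0}^{n-1}\psi_{2^j\delta}$, with $\|\varphi_{2^n\delta}\|_2^2\leq C\delta^{-\varepsilon}$ and $n\leq C\log(1/\delta)$. So (\ref{e:split}) gives a decomposition $\varphi_\delta*\mu^x=F'_x+E'_x$ with
\[
\int\|F'_x\|_2^2\,d\nu(x)\leq C\delta^{\beta-k-\varepsilon},\qquad\int\|E'_x\|_1\,d\nu(x)\leq C\delta^c.
\]
Let $N_x$ be the $\delta$-neighbourhood of $\{u:\mu^x(B(u,\delta))>\delta^{\alpha'}\}$ and let $g=\varphi_\delta*\mu^x$. By the choice of $\varphi$ we have $g\geq c\delta^{\alpha'-k}$ on $N_x$ and $h_{\alpha'}(\mu^x,\delta)\leq C\int_{N_x}g$. At every point $g\leq2|E'_x|$ or $g\leq2|F'_x|$. Therefore
\[
h_{\alpha'}(\mu^x,\delta)\leq C\|E'_x\|_1+C\delta^{k-\alpha'}\|F'_x\|_2^2.
\]
The integral of the right-hand side is at most $C\delta^c+C\delta^\varepsilon$, as required.\medskip

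Starting from $\mathbf{P}(0)$ and applying the two steps finitely many times, we obtain $\mathbf{P}(\alpha)$ for any given $\alpha<\min\{\tau,k\}$. Since $\tau<t$ is arbitrary, (i) follows. If $t>k$ we take $\tau=k$ and apply Step 1 once more with $\alpha=k-\gamma/2$. Then $\int\|F_x\|_2^2\,d\nu\leq C\delta^{\gamma/2}$. The function $\psi_\delta*\mu^x$ is supported in a fixed ball, so its $L^1$ norm is at most $C\|F_x\|_2+\|E_x\|_1$. This proves (ii).
\end{proof}

We now construct measures on $K$. Assume for the moment that we are in case (a) of Theorem \ref{t:curved}. The closure $G$ of $\{T_S:S\in\cS\}$ is a closed subsemigroup of $\mathbb{O}_d$, and so it is a compact Lie group. Let $G^\circ$ be its identity component and let $H$ be the commutator subgroup of $G^\circ$. Then $H$ is compact, connected and semisimple (possibly trivial), and every coset of $H$ in $G^\circ$ contains a central element of $G^\circ$. Put $\cS^\circ=\{S\in\cS:T_S\in G^\circ\}$. Since $G^\circ$ is open in $G$, the orthogonal parts of $\cS^\circ$ are dense in $G^\circ$.

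The \textit{type} of $S\in\cS^\circ$ is the pair $(r_S,T_SH)$. The group $G^\circ/H$ is abelian, so the type of a composition does not depend on the order of the factors. The next lemma is a variant of the approximation theorems of Farkas \cite[Theorems 1.3 and 1.5]{Fa}, and its counting argument goes back to Peres and Shmerkin \cite[Proposition 6]{PS}. It makes the rotations equal modulo $H$ and well spread along $H$.

\begin{lem}\label{l:block}
Let $0<t<\dim_HK$ and $\eta>0$. There is a finite family $\Phi\subseteq\cS^\circ$ such that
\begin{enumerate}
\item[(i)] all $S\in\Phi$ have the same type, and their common ratio $r$ satisfies $|\Phi|\geq r^{-t}$,
\item[(ii)] the sets $S(K)$, $S\in\Phi$, are disjoint, and no affine hyperplane meets all of them,
\item[(iii)] the $T_S$, $S\in\Phi$, are $\eta$-dense in their common coset of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t<t'<\dim_HK$. For small $\delta$, cover $K$ by cylinders of diameter comparable to $\delta$ and take a maximal disjoint subfamily. Balls of radius $C\delta$ around its members cover $K$, so it has at least $\delta^{-t'}$ members. Each of the corresponding paths can be extended by a bounded number of edges to give an element of $\cS^\circ$. We obtain $\Phi_0\subseteq\cS^\circ$ with disjoint images of $K$ and $\sum_{S\in\Phi_0}r_S^t>1$. The $n$-fold compositions of members of $\Phi_0$ have at most $(n+1)^{|\Phi_0|}$ types. Hence there is a family $\Phi_1$ of a single type, with disjoint images of $K$, for which $\sum_{S\in\Phi_1}r_S^t$ is as large as we wish.

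Next choose $R_0,\dots,R_d\in\cS$ whose images of $K$ lie very close to $d+1$ affinely independent points of $K$. These images are disjoint and no hyperplane meets all of them. Replacing the $R_i$ by powers, we may assume that they lie in $\cS^\circ$. Let $\Phi_2$ consist of the $d+1$ cyclic rearrangements of $R_0\circ\dots\circ R_d$. It has a single type and satisfies (ii).

For every $h\in H$ there are $V,V'\in\cS^\circ$ of the same type with $T_V$ arbitrarily close to $h$ and $T_{V'}$ arbitrarily close to the identity. Indeed, this property passes to products, so it is enough to consider $h=g_1g_2g_1^{-1}g_2^{-1}$ with $g_1,g_2\in G^\circ$. Take $A_1,A_2,B_1,B_2\in\cS^\circ$ whose orthogonal parts approximate $g_1,g_2,g_1^{-1},g_2^{-1}$, and put $V=A_1A_2B_1B_2$ and $V'=A_1B_1A_2B_2$. Now let $V_i,V_i'$ be such maps for the points $h_1,\dots,h_m$ of a sufficiently fine net in $H$. The maps $V_1'\cdots V_{i-1}'V_iV_{i+1}'\cdots V_m'$ form a family $\Phi_3$ of a single type. Their orthogonal parts approximate the $h_i$, and so are $\eta/2$-dense in their coset.

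Let $\Phi=\{R\circ S\circ V_{R,S}:R\in\Phi_2,\ S\in\Phi_1\}$, where the $V_{R,S}\in\Phi_3$ are still to be chosen. Then (ii) holds, and (i) holds if $\sum_{S\in\Phi_1}r_S^t$ is large enough. By the choice of $V_{R,S}$ we can place the orthogonal part of each map within $\eta/2$ of any prescribed point of the common coset. If $\Phi_1$ is large, the prescribed points can run through an $\eta/2$-net. This gives (iii).
\end{proof}

The rotations along $H$ will be controlled by a theorem of Varj\'u, which Jin and Sahlsten \cite{JS1} used in a similar way for $H=\mathbb{SO}_d$.

\begin{lem}\label{l:mix}
There are $\eta_0>0$ and $a_0\in(0,1)$, depending only on $H$, with the following property. Let $h_1,\dots,h_n$ be independent random elements of $H$ whose laws belong to a fixed finite set of measures with $\eta_0$-dense supports. Then $h=h_1\cdots h_n$ can be coupled with a Haar distributed $h'\in H$ so that $\E\|h-h'\|\leq C\exp(-n^{a_0})$, where $C$ depends only on $H$ and the finite set.
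\end{lem}

\begin{proof}
We may assume that $H$ is not trivial. Let $\Delta$ be the Laplacian of a bi-invariant metric on $H$, and let $V_M$ be the span of the eigenfunctions of $-\Delta$ with eigenvalues in $(0,M]$. For a probability measure $m$ let $1-\gap_M(m)$ be the norm of convolution by $m$ on $V_M\subseteq L^2(H)$. By \cite[Theorem 6]{Va} there are $M_0,c,p>0$, depending only on $H$, such that
\[
\gap_M(m)\geq c\,\gap_{M_0}(m)(\log M)^{-p}\quad\text{for all }m\text{ and all }M\geq2.
\]
Suppose that $\gap_{M_0}(m)=0$. Then some unit vector of $V_{M_0}$ has the same translate $w$ under all elements of $\spt m$. If $\spt m$ is $\eta_0$-dense and $\eta_0$ is small, all its translates lie within $\frac12$ of $w$. This is impossible, because their Haar average is zero. So $\gap_{M_0}$ is positive on our finite set of laws.

Let $u$ be a $1$-Lipschitz function on $H$ of mean zero, and let $\mathcal{A}$ be the operator that averages translates by $h$. It commutes with $\Delta$. For small $\varepsilon>0$, standard heat kernel bounds give $\|u-e^{\varepsilon\Delta}u\|_\infty\leq C\sqrt\varepsilon$ and
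\[
\|\mathcal{A}e^{\varepsilon\Delta}u\|_\infty\leq C\varepsilon^{-\dim H}\|\mathcal{A}e^{\varepsilon\Delta/2}u\|_2\leq C\varepsilon^{-\dim H}\bigl(e^{-\varepsilon M/2}+e^{-cn(\log M)^{-p}}\bigr).
\]
Take $a_0=1/(p+2)$, $\varepsilon=\exp(-2n^{a_0})$ and $M=\varepsilon^{-2}$. Then $|\E u(h)|\leq C\exp(-n^{a_0})$, and Kantorovich duality gives the coupling.
\end{proof}

We call a family as in Lemma \ref{l:block}, with $\eta=\eta_0$, a \textit{block of exponent $t$}. Translate so that $0\in K$. Let $\Phi_1,\Phi_2,\dots$ now be any sequence of blocks, with ratios $r_1,r_2,\dots$. Choose $S_j\in\Phi_j$ independently and uniformly, and let $\mu$ be the law of $\lim_nS_1\circ\dots\circ S_n(0)$. This is a measure on $K$.

For $\rho\in(0,1]$ let $n\geq0$ be the least integer with $r_1\cdots r_n\leq\rho$. The sets $S_1\circ\dots\circ S_n(K)$ divide $\spt\mu$ into disjoint \textit{cells}. We denote this partition by $\cP_\rho$. It becomes finer as $\rho$ decreases. For $I\in\cP_\rho$ let $p_I=\mu(I)$ and let $\mu_I$ be the normalised restriction of $\mu$ to $I$. Then
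\begin{equation}\label{e:cells}
\mu_I=x_I+\rho\,T_I\mu_{(\rho)},
\end{equation}
where $x_I=S_1\circ\dots\circ S_n(0)$ and $T_I=T_{S_1}\cdots T_{S_n}$. The measure $\mu_{(\rho)}$ is the one defined by $\Phi_{n+1},\Phi_{n+2},\dots$, scaled by $r_1\cdots r_n/\rho$. It does not depend on $I$.

Let $\cF$ be a finite collection of blocks of exponent $t$, with smallest ratio $r_{\min}$. Let $\cM$ consist of the measures defined by sequences from $\cF$ and their images under the maps $\theta O$, where $\theta\in[r_{\min},1]$ and $O\in\mathbb{O}_d$. This family is admissible with exponent $t$. Indeed, distinct cells of $\cP_\rho$ are at distance at least $c\rho$ and have mass at most $\rho^t$, which gives (M1). By Lemma \ref{l:block}(ii) and compactness, every hyperplane is at distance at least $c$ from one of the sets $S(K)$, $S\in\Phi_1$, which gives (M2). Property (M3) follows from (\ref{e:cells}) after scaling. Also $\mu_{(\rho)}\in\cM$.

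In case (b) we carry out this construction in each factor, with its own blocks and its own sequence. There $G^\circ$ is trivial. We take products of the measures and of the cells, and (\ref{e:cells}) holds with $T_I$ equal to the identity. The orthogonal images of products of members of the one-dimensional families form an admissible family $\cM$. Its exponent $t$ is the sum of the exponents of the factors, and can be any number in $(0,\dim_HK)$. In this case $\cF$ stands for the $d$ finite collections together. From now on we treat both cases at once.

Put $\omega(\rho)=\exp(-(\log(1/\rho))^{a_0/2})$.

\begin{lem}\label{l:linearise}
Let $\mu$ be defined by a sequence from $\cF$, and choose $I\in\cP_\rho$ with probability $p_I$. Then $I$ can be coupled with a point $x$ of law $\mu$, and a random $O\in\mathbb{O}_d$ independent of $x$, so that
\[
\Theta=\sup_{|y|\leq A}\Bigl|\frac{f(x_I+\rho T_Iy)-f(x_I)}\rho-Df(x)Oy\Bigr|
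\]
satisfies $\E\Theta\leq C\omega(\rho)$. The constant depends on $\cF$ and $f$, but not on the sequence or on $\rho$.
\end{lem}

\begin{proof}
By Taylor's formula $\Theta\leq C(\rho+|x-x_I|+\|T_I-O\|)$. In case (b) we let $O$ be the identity and choose $x$ according to $\mu_I$.

In case (a) the cell $I$ is given by $S_1,\dots,S_n$ with $n\geq c\log(1/\rho)$. Put $m=\lfloor n/2\rfloor$. We generate $x$ from $S_1,\dots,S_m$ and from new independent choices of all later maps. Then $x$ has law $\mu$ and $|x-x_I|\leq Ce^{-cn}$. Write $T_{S_j}=z_jh_j$, where $h_j\in H$ and $z_j$ is a central element of $G^\circ$ that depends only on the block $\Phi_j$. By Lemma \ref{l:mix} we couple $h_{m+1}\cdots h_n$ with a Haar distributed $h'$, independently of $S_1,\dots,S_m$ and $x$. Put $O=z_1\cdots z_nh_1\cdots h_mh'$. By the invariance of Haar measure, $O$ is independent of $x$. Moreover $\E\|T_I-O\|\leq C\exp(-(n/2)^{a_0})\leq C\omega(\rho)$.
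\end{proof}

In the proof below, the case $s\leq k$ is a version of the method of local entropy averages \cite{HS}. For $s>k$ we sum the $L^1$ norms of $\psi_\delta*f\mu$ over dyadic scales and use that these norms behave well under rescaling, as was done for linear maps in \cite{JS1,ARW}.\medskip

\noindent\textit{Proof of Theorem \ref{t:curved}.} The map $f$ is Lipschitz on $K$. Hence $\dim_Hf(K)\leq s$, and if $s>k$ then $\dim_H(K\cap f^{-1}(y))\leq s-k$ for $\cL^k$-almost every $y$, by \cite[Theorem 7.7]{Ma}. It remains to prove the lower bounds, and for these we may pass to a small copy of $K$ on which $f$ is curved everywhere. So we replace $f$ by $f\circ S$ for a suitable $S\in\cS$, or a product of such maps in case (b), and multiply by a cut-off function. By compactness we may then assume that $f$ is as in Proposition \ref{p:proj} and that $K\subseteq\Omega$.\medskip

\textit{The case $s\leq k$.} Let $0<\alpha<t<s$, and let $\mu$ be defined by a sequence from a finite collection $\cF$ of exponent $t$. For $j\geq3$ put $\sigma_j=\exp(-(\log j)^2)$, and let $\rho_3=1$ and $\rho_{j+1}=\sigma_j\rho_j$. Put $C_3=3+2A\Gamma$. Call a point $w$ of a cell $I\in\cP_{\rho_j}$ \textit{bad at level $j$} if
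\[
f\mu_I\bigl(B(f(w),C_3\rho_{j+1})\bigr)>((C_3+2)\sigma_j)^\alpha.
\]
We use the coupling of Lemma \ref{l:linearise} with $\rho=\rho_j$. When $\Theta\leq\sigma_j$, the bad points have $\mu_I$-measure at most $h_\alpha((O\mu_{(\rho_j)})^x,(C_3+2)\sigma_j)$. We condition on $O$ and apply Proposition \ref{p:proj}(i) with $\nu=\mu$. It follows that the points which are bad at level $j$ have $\mu$-measure at most $C\sigma_j^c+C\omega(\rho_j)/\sigma_j$. This is summable in $j$. So there are $j_0$ and a set $X$ with $\mu(X)>0$ none of whose points is bad at a level $j\geq j_0$.

Fix $y\in\R^k$, and let $m_j$ be the total mass of the cells of $\cP_{\rho_j}$ that meet $X\cap f^{-1}(B(y,\rho_j))$. Suppose that $I\in\cP_{\rho_j}$ contains a cell counted in $m_{j+1}$. Then $I$ is counted in $m_j$, and it contains a point $w\in X$ with $|f(w)-y|<\rho_{j+1}$. All the cells in $I$ that are counted in $m_{j+1}$ are mapped by $f$ into $B(f(w),C_3\rho_{j+1})$. Hence $m_{j+1}\leq C\sigma_j^\alpha m_j$ for $j\geq j_0$, and
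\[
f(\mu|_X)(B(y,\rho_j))\leq m_j\leq C^j\rho_j^\alpha=\rho_j^{\alpha-o(1)}
\]
uniformly in $y$. Since $\log\rho_{j+1}/\log\rho_j\to1$, the mass distribution principle gives $\dim_Hf(K)\geq\alpha$. Thus $\dim_Hf(K)=s$, and $f|_K$ is dimension conserving with $\delta=0$.\medskip

\textit{The case $s>k$.} First let $\mu$ be defined by a sequence from a finite collection $\cF$ of exponent $t>k$. By rescaling, (\ref{e:move}), Lemma \ref{l:linearise} and Proposition \ref{p:proj}(ii), for $\rho,\sigma\in(0,1]$ we have
\[
\sum_{I\in\cP_\rho}p_I\|\psi_{\sigma\rho}*f\mu_I\|_1\leq\E\|\psi_\sigma*(O\mu_{(\rho)})^x\|_1+\frac{C\,\E\Theta}\sigma\leq C\sigma^c+\frac{C\omega(\rho)}\sigma.
\]
We now put $\rho_n=2^{-n}\exp((\log n)^2)$ and take $\rho=\rho_n$ and $\sigma=\exp(-(\log n)^2)$. The right-hand side decays faster than any power of $n$. So there is $n(\cF)$, independent of the sequence, such that
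\begin{equation}\label{e:sum}
\sum_{I\in\cP_{\rho_n}}p_I\|\psi_{2^{-n}}*f\mu_I\|_1\leq n^{-4}\quad\text{for all }n\geq n(\cF).
\end{equation}

To avoid a loss of dimension we let the blocks improve slowly. Take $k<t_1<t_2<\dots$ with $t_i\to s$, and blocks $\Psi_i$ of exponent $t_i$. The collection $\cF_i=\{\Psi_1,\dots,\Psi_i\}$ has exponent $t_1$. Choose integers $n_1<n_2<\dots$ such that $n_i\geq n(\cF_i)$ and the sets $S(K)$, $S\in\Psi_i$, are at distance at least $1/n_i$ from each other. Form a sequence of blocks by repeating $\Psi_1$ until the product of the ratios is at most $4^{-n_2}$, then repeating $\Psi_2$ until it is at most $4^{-n_3}$, and so on. In case (b) we do this in every factor, with the same $n_i$ and with exponents that increase to the dimension of that factor.

From now on $\mu$ is the measure defined by this sequence. The exponents of the blocks tend to $s$, and for $i\geq2$ the block $\Psi_i$ is used in forming $\cP_\rho$ only if $\rho<4^{-n_i}$. Hence for every $t<s$, all small $\rho$ and distinct $I,J\in\cP_\rho$,
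\begin{equation}\label{e:size}
p_I\leq C_t\rho^t,\qquad\dist(I,J)\geq\frac{c\rho}{\log(1/\rho)}.
\end{equation}

Let $n_i\leq n<n_{i+1}$. Our sequence agrees with a sequence from $\cF_i$ until the product of the ratios is below $4^{-n}$. So the two measures have corresponding cells at scale $\rho_n$, with the same weights, and the measures on corresponding cells can be coupled within distance $C4^{-n}$. By (\ref{e:move}), the estimate (\ref{e:sum}) holds for $\mu$ with an extra error $C2^{-n}$. The $\rho_n$ are eventually decreasing, so the triangle inequality gives
\[
\sum_{I\in\cP_{\rho_m}}p_I\|\psi_{2^{-n}}*f\mu_I\|_1\leq2n^{-4}
\]
for all large $m$ and all $n\geq m$. Therefore $\varphi_{2^{-n}}*f\mu_I$ converges in $L^1$ as $n\to\infty$. Thus $f\mu_I$ has a density $g_I$ for every $I\in\cP_{\rho_m}$, the measure $f\mu$ has a density $g$, and
\[
\sum_{I\in\cP_{\rho_m}}p_I\|g_I-\varphi_{2^{-m}}*g_I\|_1\leq Cm^{-3}.
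\]

Let $I_m(w)$ be the cell of $\cP_{\rho_m}$ that contains $w$, and put $\Lambda_m=2^{mk+1}\|\varphi\|_\infty$. Since $\varphi_{2^{-m}}*g_I\leq\Lambda_m/2$, we have $g_I\leq2|g_I-\varphi_{2^{-m}}*g_I|$ wherever $g_I>\Lambda_m$. Hence
\[
\mu\{w:g_{I_m(w)}(f(w))>\Lambda_m\}=\sum_{I\in\cP_{\rho_m}}p_I\int_{\{g_I>\Lambda_m\}}g_I\leq Cm^{-3}.
\]
By the Borel--Cantelli lemma, $\mu$-almost every $w$ satisfies $g_{I_m(w)}(f(w))\leq\Lambda_m$ for all large $m$.

Disintegrate $\mu=\int\mu_y\,g(y)\,dy$, where $\mu_y$ is a probability measure on $K\cap f^{-1}(y)$. For $f\mu$-almost every $y$ we have $\mu_y(I)=p_Ig_I(y)/g(y)$ for all of the countably many cells $I$. Let $t<s$. By (\ref{e:size}), for $f\mu$-almost every $y$, for $\mu_y$-almost every $w$ and for all large $m$,
\[
\mu_y\bigl(B(w,c\rho_m/\log(1/\rho_m))\bigr)\leq\mu_y(I_m(w))\leq\frac{C_t\rho_m^t\Lambda_m}{g(y)}.
\]
The radius on the left is $2^{-m(1+o(1))}$, and the right-hand side is $2^{-m(t-k+o(1))}$. So the lower local dimension of $\mu_y$ is at least $t-k$ almost everywhere. Letting $t\to s$ along a sequence, we get $\dim_H(K\cap f^{-1}(y))\geq s-k$ for $f\mu$-almost every $y$. These $y$ form a set of positive Lebesgue measure, because $f\mu$ is absolutely continuous. In particular $f|_K$ is dimension conserving with $\delta=s-k$.\hfill$\square$\medskip

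\noindent\textit{Proof of Theorem \ref{t:plane}.} Suppose that (iii) fails. On a small disc where $\nabla f\neq0$ we can write $f=g\circ L$, where $L$ is a linear functional and $g$ is a diffeomorphism between intervals. Take a planar set from Theorem \ref{t:linear} of dimension greater than $1$. The disc contains a similar copy $K$ of it on which $L$ is injective and has a null image. The same is then true of $f$, so (i) and (ii) fail.

Now assume (iii) and put $W=D^2f\,(\nabla f)^\perp$, where $\perp$ denotes rotation by a right angle. Then $f$ is curved wherever $W\neq0$. Where $\nabla f\neq0$, the gradient of the argument of $\nabla f$ is $W/|\nabla f|^2$. If $W$ vanished identically, then $v\cdot\nabla f$ would vanish on an open set for some $v\neq0$, and hence on $U$. So $W$ is not identically zero.

Let $K\subseteq U$ be a self-similar set that is not contained in a line, and suppose that $W$ vanishes on $K$. By analyticity, not all derivatives of $W$ vanish on $K$. So there is an analytic function that vanishes on $K$ and has nonzero gradient at some point of $K$. Near this point $K$ lies in an analytic curve. A copy $S(K)$ of small ratio $r$ near the point lies within $O(r^2)$ of a line, and so $K$ lies within $O(r)$ of a line. Letting $r\to0$ gives a contradiction. Thus $f$ is curved at some point of $K$, and Theorem \ref{t:curved} applies. This proves (ii), and it proves (i) for such $K$.

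Finally let $K$ lie in a line $\ell$. We may assume that $K$ has more than one point. Let $J$ be a component of $U\cap\ell$ that meets $K$. Then $J$ contains a similar copy of $K$ inside $K$. If $f$ is constant on $J$, dimension is conserved with $\delta=\dim_HK$. Otherwise the derivative of $f$ along $J$ has isolated zeros, so $f$ is bi-Lipschitz on a smaller copy of $K$. Then dimension is conserved with $\delta=0$.\hfill$\square$

\end{document}
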